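# The Linial–Nisan exponent for AC⁰ and nearly optimal generators for DNFs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial and Nisan conjectured that $\log^{d-1}m$-wise independence fools circuits of depth $d$ and size $m$. The best known exponent was $3d+O(1)$ in general, and $2$ for $d=2$. We prove the conjectured exponent: independence of order $\log^{d-1}m\cdot(\log(1/\varepsilon)+(\log\log m)^2)$ suffices for error $\varepsilon$. This is tight apart from the $(\log\log m)^2$ term. The proof extends to small-bias distributions and gives pseudorandom generators with seed length $\widetilde O(\log^{d-1}m)\cdot\log(1/\varepsilon)$. For DNFs and CNFs with constant error, the seed length drops from $\widetilde O(\log^2m)$ to $\widetilde O(\log m)$. Separately, we give a deterministic polynomial-time algorithm that estimates the acceptance probability of a DNF to inverse-polylogarithmic additive error.

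## 1. Introduction

A distribution $\mu$ on $\{0,1\}^n$ *$\varepsilon$-fools* $f$ if $|\mathbb E_\mu f-\mathbb Ef|\le\varepsilon$, where $\mathbb E$ denotes the uniform expectation. It is *$(K,\delta)$-biased* if every $\pm1$-valued parity of between $1$ and $K$ variables has expectation at most $\delta$ in absolute value. The case $\delta=0$ is $K$-wise independence. Circuits have AND and OR gates of unbounded fan-in and free negations. Size counts wires, and the depth $d$ is constant.

### Previous work

*Bounded independence.* Linial and Nisan [LN90] conjectured that $\log^{d-1}m$-wise independence fools depth-$d$, size-$m$ circuits with constant error. For $d=2$, Bazzi [Baz09] proved the bound $O(\log^2(m/\varepsilon))$. His proof was simplified by Razborov [Raz09], and the bound was sharpened to $O(\log m\log(m/\varepsilon))$ [DETT10, Tal17]. Braverman [Bra10] proved $\log^{O(d^2)}(m/\varepsilon)$ for all $d$. Tal [Tal17] and Harsha and Srinivasan [HS19] improved this to $\log^{3d+O(1)}m\cdot\log(1/\varepsilon)$.

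*Generators.* Following [TX13, ST19, Kel21], Lyu [Lyu22] obtained seed length $O(\log^{d-1}m\cdot\log(m/\varepsilon)\cdot\log\log m)$. For $d=2$ this matches [DETT10, Tal17]. For DNFs of width $w$, Gopalan, Meka and Reingold [GMR13] obtained $\widetilde O(w^2+w\log(1/\varepsilon))+O(\log\log n)$. To our knowledge, seed length $o(\log^2m)$ was not known for DNFs, even with constant error.

*Counting.* For a DNF of length $N$ and additive error $1/\mathrm{polylog}\,N$, the best deterministic running time we know of is $N^{\widetilde O(\log\log N)}$ [GMR13]. This improved on Luby and Veličković [LV96].

### Results

**Theorem 1.** Fix $d\ge2$. For all $m\ge4$ and $0<\varepsilon\le1/2$, there are
$$K=O\Big(\log^{d-1}m\cdot\big(\log(1/\varepsilon)+(\log\log m)^2\big)\Big),\qquad \delta=2^{-O(K\log\log m)}$$
such that every $(K,\delta)$-biased distribution $\varepsilon$-fools every circuit of depth $d$ and size $m$. In particular, every $K$-wise independent distribution does.

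**Theorem 2.** For DNFs and CNFs of width $w\ge2$ and any size, the same holds with $K=O(w(\log(1/\varepsilon)+\log^2w))$ and $\delta=w^{-O(K)}$.

A $(K,\delta)$-biased distribution can be sampled explicitly from $O(\log(K/\delta)+\log\log n)$ bits [NN93]. This gives the following.

**Corollary 3.** For $m\ge n$, there is an explicit $\varepsilon$-error generator for depth-$d$, size-$m$ circuits with seed length
$$O\Big(\log^{d-1}m\cdot\big(\log(1/\varepsilon)+(\log\log m)^2\big)\cdot\log\log m\Big).$$
For width-$w$ DNFs and CNFs, the seed length is $O(w\log w\,(\log(1/\varepsilon)+\log^2w)+\log\log n)$.

**Theorem 4.** For every constant $a>0$, there is a deterministic polynomial-time algorithm that, given a DNF $f$ of length $N$, estimates $\mathbb Ef$ to within $\pm(\log N)^{-a}$.

**Tightness.** The value of $K$ in Theorem 1 is optimal up to a constant factor when $2^{-\sqrt m}\le\varepsilon\le2^{-(\log\log m)^2}$, by an example of Mansour (see [LV96]). Take $t\le\sqrt m$ disjoint groups of $\ell=\Omega(\log^{d-1}m)$ bits, and accept if every group has even parity. This function has depth $d$, size $m$ and mean $2^{-t}$. The uniform distribution on strings of odd total parity is $(t\ell-1)$-wise independent and is never accepted.

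For constant error and $d=2$, Corollary 3 is within a factor $O((\log\log m)^3)$ of the $\Omega(\log m)$ lower bound. For larger $d$, lowering the exponent $d-1$ would improve the exponent $1/(d-1)$ in explicit circuit lower bounds. The best such bound is $2^{\Omega((n\log n)^{1/(d-1)})}$, due to Li and Zhong [LZ26] following work of OpenAI and Chukhin.

We do not remove the $(\log\log m)^2$ term, so the constant-error conjecture is proved only up to that factor. For $\varepsilon\le1/m$, our seed length equals Lyu's.

### Method

We show that a circuit is close to its Fourier truncation under $\mu$, and not only under the uniform distribution.

Section 3 uses a hybrid argument over the leaves of a formula to show that truncation almost commutes with multiplication by the formula. The identity resembles the decomposition of Forbes and Kelley [FK18], but needs neither noise nor a read-once assumption. It already gives $K=O(\log^{d-1}m\log(m/\varepsilon))$.

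The extra $\log m$ comes from summing over the leaves. To remove it, Section 4 truncates smoothly and bounds the commutator by a single function that does not depend on which term is satisfied. Section 5 combines this with the first-satisfied-term decomposition of [Baz09, Raz09] to handle DNFs. Section 6 handles higher depth using random blocks of variables. Unlike the blocks in [LV96, Lyu22], ours appear only in the analysis. Section 7 proves Theorem 4 and is independent of the rest.

## 2. Preliminaries

Logarithms are base 2. Hidden constants may depend on $d$, or on $a$ in Section 7. We make no attempt to optimize constants.

Write $v=\sum_A\hat v(A)\chi_A$, where $\chi_A(x)=(-1)^{\sum_{u\in A}x_u}$. Let $v^{\le t}$ and $v^{>t}$ be the parts of degree at most $t$ and greater than $t$. Let $\|v\|$ and $\|v\|_\mu$ be the $L_2$ norms under the uniform distribution and under $\mu$. Let $\|v\|_{\rm sp}=\sum_A|\hat v(A)|$.

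If $\mu$ is $(2K,\delta)$-biased and $\deg P\le K$, then expanding $P^2$ and $P$ in characters gives
$$\|P\|_\mu\le\|P\|+\sqrt\delta\,\|P\|_{\rm sp},\qquad|\mathbb E_\mu P-\mathbb EP|\le\delta\|P\|_{\rm sp}.\tag{1}$$

A *formula* is a tree of AND and OR gates with literals at its leaves. A literal has depth 0. Let $\mathcal C_d(M)$ be the class of ANDs of formulas of depth at most $d-1$, with at most $M$ leaves in total. This class contains the constant $1$ and is closed under shifts $x\mapsto x\oplus z$.

A $p$-random restriction $\rho$ independently leaves each variable free with probability $p$, and otherwise sets it uniformly. A function $F$, with any range, is *$\lambda$-critical* ($\lambda\ge1$) if
$$\Pr[\mathrm{DT}(F|_\rho)\ge t]\le(p\lambda)^t\quad\text{for all }p\text{ and }t,$$
where DT is decision-tree depth. We use two known switching lemmas.

**Fact 5.**

(a) A formula of depth $d\ge1$ with at most $M\ge2$ leaves is $O(\log^{d-1}M)$-critical ([Ros19]; [HMS23, Theorem 1.1]).

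(b) Given a list of terms of width at most $w$, the function that returns the first satisfied term, or "none", is $O(w)$-critical.

Part (b) is Håstad's switching lemma [Hås89] in its standard form for the canonical decision tree; see [Tha22] or [Lyu22, §5]. That tree examines the terms in order, so it finds the first satisfied one.

The following consequences are essentially those of [LMN93, Man95, Tal17].

**Lemma 6.** Let $F=(F_i)_i$ be a $\lambda$-critical vector-valued function.

(a) If $\sum_iF_i(x)^2\le1$ for all $x$, then $\sum_i\|F_i^{>t}\|^2\le2\cdot2^{-t/(4\lambda)}$.

(b) If $\sum_i|F_i(x)|\le1$ for all $x$, then $\sum_i\|F_i^{\le t}\|_{\rm sp}\le2(4\lambda)^t$.

*Proof.* Take $p=1/(4\lambda)$, so that $\mathbb E\,2^{\mathrm{DT}(F|_\rho)}\le2$. For (a), degree is at most decision-tree depth, so
$$\sum_{i,A}(1+p)^{|A|}\hat F_i(A)^2=\mathbb E_\rho\sum_{i,A}2^{|A|}\widehat{F_i|_\rho}(A)^2\le2.$$
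Now use $1+p\ge2^p$. For (b), the indicator of a leaf of a decision tree has spectral norm 1. Hence
$$\sum_{i,A}p^{|A|}|\hat F_i(A)|\le\mathbb E_\rho\sum_i\|F_i|_\rho\|_{\rm sp}\le\mathbb E\,2^{\mathrm{DT}(F|_\rho)}\le2.\qquad\square$$

## 3. Truncation almost commutes with circuits

Write $\Pi v=v^{\le K}$.

**Lemma 7 (transfer).** Let $\mu$ be $(2K+2,\delta)$-biased, and let $P$ be a real function. Suppose that every $h\in\mathcal C_d(M)$ satisfies
$$\|(hP)^{>K}\|\le\eta\quad\text{and}\quad\sqrt\delta\,\|\Pi(hP)\|_{\rm sp}\le\eta.$$
Then every formula $g$ of depth at most $d$ with at most $M$ leaves satisfies
$$\|g\,\Pi P-\Pi(gP)\|_\mu\le4M\eta.$$

*Proof.* Call a child of a gate *neutral* if it has value 1 under an AND gate, or value 0 under an OR gate. Fix a leaf $\tau$ with literal $\ell_\tau$, and consider the gates on the path from the root to $\tau$. Let $v_\tau$ indicate that all their children to the left of the path are neutral. Let $G_\tau$ indicate the same for the children to the right. Both $v_\tau$ and $\ell_\tau v_\tau$ lie in $\mathcal C_d(M)$.

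Switch the leaves from reading $y$ to reading $x$, one at a time, from right to left. A change at a leaf reaches the output exactly when all these children are neutral. Thus
$$g(x)-g(y)=\sum_\tau G_\tau(x)\,\big(\ell_\tau(x)-\ell_\tau(y)\big)\,v_\tau(y).$$
Multiply by $P(y)$, apply $\Pi$ in the variable $y$, and then set $y=x$. This gives
$$g\,\Pi P-\Pi(gP)=\sum_\tau G_\tau Q_\tau,\qquad Q_\tau=\ell_\tau\Pi(v_\tau P)-\Pi(\ell_\tau v_\tau P).$$

The polynomial $Q_\tau$ has degree at most $K+1$, and $\sqrt\delta\|Q_\tau\|_{\rm sp}\le2\eta$. It also equals $(\ell_\tau v_\tau P)^{>K}-\ell_\tau(v_\tau P)^{>K}$, so $\|Q_\tau\|\le2\eta$. By (1), $\|Q_\tau\|_\mu\le4\eta$. Since $|G_\tau|\le1$, the triangle inequality finishes the proof. $\square$

**Corollary 8.** Let $d\ge1$ and $M\ge4$. Formulas of depth $d$ with at most $M$ leaves are $\varepsilon$-fooled by every $(2K+2,\delta)$-biased distribution, for some $K=O(\log^{d-1}M\cdot\log(M/\varepsilon))$ and $\delta=2^{-O(K\log\log M)}$.

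*Proof.* By Fact 5(a) and Lemma 6, we can apply Lemma 7 with $P=1$ and $\eta=\varepsilon/(5M)$, and also ensure $\delta\|\Pi g\|_{\rm sp}\le\eta$. Then $\|g-\Pi g\|_\mu\le4M\eta$ and $|\mathbb E_\mu\Pi g-\mathbb Eg|\le\eta$. $\square$

## 4. Smooth truncation

**Blocks.** Fix disjoint, possibly empty, blocks $R_1,\dots,R_B\subseteq[n]$. The *standard case* is $B=n$ and $R_b=\{b\}$. For $Y\subseteq[B]$, let $x^Y$ be $x$ with all blocks in $Y$ flipped. Put $v_x(Y)=v(x^Y)$, and view $v_x$ as a function on $\{0,1\}^B$.

Let $o(A)=\{b:|A\cap R_b|\text{ is odd}\}$. For $U\subseteq[B]$ and $\psi:\mathbb Z\to\mathbb R$, define linear operators by
$$D_U\chi_A=\mathbf 1[U\subseteq o(A)]\,\chi_A,\qquad\psi(L)\chi_A=\psi(|o(A)|)\,\chi_A.$$
Since $(\chi_A)_x=\chi_A(x)\chi_{o(A)}$, these operators act on each $v_x$ as the standard-case operators on $\{0,1\}^B$. Also, $\|v\|^2=\mathbb E_x\|v_x\|^2$.

**The cutoff.** Fix integers $s\ge2$ and $k\ge2^{18}H^2s$, where $H=\sum_{l\le s}1/l$. Write $v^{\rm hi}$ for the part of $v$ on characters with $|o(A)|>k$.

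We use the classical convolution construction of a cutoff [Hör83, §1.3]. Let $u_l$ be the uniform distribution on $\{0,\dots,\lceil k/(Hl)\rceil-1\}$, and put
$$\phi=\mathbf 1_{(-\infty,2k]}*u_1*\cdots*u_s.$$
Then $0\le\phi\le1$, with $\phi(t)=1$ for $t\le2k$ and $\phi(t)=0$ for $t\ge3k$. Let $\sigma$ be the shift $\sigma\psi(t)=\psi(t+1)$. The $\ell_1$ norm of $(1-\sigma)u_l$ is at most $2Hl/k$. Therefore $|(1-\sigma)^j\phi|\le(2Hj/k)^j$ for $1\le j\le s$.

From now on, the indices $j,r$ range over $1\le j\le s$ and $0\le r\le j$. Define
$$\phi_{j,r}=\Big(\frac{1-\sigma}2\Big)^j(-1-\sigma^{-1})^r\phi,\qquad W_{j,r}=256^j(s/j)^{2j-r}.$$
We have $|\phi_{j,r}|\le(2Hj/k)^j$, and $\phi_{j,r}(t)=0$ unless $k<t<4k$. In that range,
$$\binom tr\Big(\frac j{4k}\Big)^r\le\Big(1+\frac j{4k}\Big)^t\le e^j.$$
Also $(s/j)^{2j-r}(4k/j)^r\le(4sk/j^2)^j$. Hence, for every integer $t\ge0$,
$$W_{j,r}\binom tr\phi_{j,r}(t)^2\le\Big(\frac{4096eH^2s}k\Big)^j\mathbf 1[t>k]\le16^{-j}\,\mathbf 1[t>k].\tag{2}$$
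We will combine this with $\sum_{j,r}4^{-j}<1$.

**A product rule.** Let $J=\phi(L)$. Then $Jv(x)=\sum_Y\kappa(Y)v(x^Y)$, where
$$\kappa(Y)=2^{-B}\sum_{O\subseteq[B]}\phi(|O|)(-1)^{|Y\cap O|}\in[-1,1].$$
Define
$$J_Sv(x)=\sum_{Y\supseteq S}\kappa(Y)v(x^Y),\qquad I_Vv(x)=\sum_{Y\cap V=\emptyset}\kappa(Y)v(x^Y).$$
Expand the conditions on $Y$ in characters. With $O=o(A)$, these two operators multiply $\chi_A$ by
$$2^{-|S|}\sum_{S'\subseteq S}(-1)^{|S'|}\phi(|O\triangle S'|)\qquad\text{and}\qquad2^{-|V|}\sum_{S'\subseteq V}\phi(|O\triangle S'|),\tag{3}$$
respectively. Both multipliers lie in $[-1,1]$. When $|S|,|V|\le s$, they vanish for $|O|\ge4k$.

In the first multiplier, each $b\in S\setminus O$ applies $(1-\sigma)/2$ to $\phi$. Each $b\in S\cap O$ applies
$$\frac{1-\sigma^{-1}}2=\frac{1-\sigma}2\,\big(1+(-1-\sigma^{-1})\big).$$
Multiplying out gives
$$J_S=\sum_{U\subseteq S}\phi_{|S|,|U|}(L)\,D_U\qquad(1\le|S|\le s).\tag{4}$$

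For a function $h$, let $c_S(h)(x)=\sum_{Y\subseteq S}(-1)^{|S\setminus Y|}h(x^Y)$. These are the multilinear coefficients of $h_x$, so $h(x^Y)=\sum_{S\subseteq Y}c_S(h)(x)$. This gives the first identity below. The second is its adjoint.
$$J(hv)=\sum_Sc_S(h)\,J_Sv,\qquad h\,Jv=\sum_SJ_S\big(c_S(h)\,v\big).\tag{5}$$

**Tameness.** Put
$$c_{j,U}(h)=\sum_{S\supseteq U,\ |S|=j}c_S(h),\qquad N_{j,r}(h)=\sum_{|U|=r}c_{j,U}(h)^2.$$
Call $h$ *tame at $x$* if $N_{j,r}(h)(x)\le W_{j,r}$ for all $j,r$.

**Lemma 9.** If $h$ is Boolean and $\mathrm{DT}(h_x)=\Delta$, then
$$N_{j,r}(h)(x)\le4^j(s/j)^{2j-r}e^{4j\Delta/s}.$$
In particular, $h$ is tame at $x$ if $\Delta\le s$.

*Proof.* Let $t=j/s$. The multilinear coefficients of a Boolean decision tree $u$ of depth $\Delta$ satisfy $\sum_St^{|S|}|u_S|\le(1+2t)^\Delta$. This follows by induction from $u=(1-Y_b)u_0+Y_bu_1$. Hence, at $x$,
$$\sum_{|U|=r}|c_{j,U}(h)|\le\binom jr\,t^{-j}(1+2t)^\Delta.$$
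For fixed $U$, the numbers $c_S(h)(x)$ with $S\supseteq U$ are the coefficients of a signed sum of the $2^r$ restrictions of $h_x$ that fix the coordinates in $U$. Hence
$$|c_{j,U}(h)|\le2^r\,t^{-(j-r)}(1+2t)^\Delta.$$
Multiply the two bounds. The last claim holds because $4e^4<256$. $\square$

The next function bounds the higher-order terms of (5) for all tame $h$ at once:
$$\Gamma v=\sum_{j,r}\Big(W_{j,r}\sum_{|U|=r}\big(\phi_{j,r}(L)D_Uv\big)^2\Big)^{1/2}.$$

**Lemma 10.**

(a) If $N_{j,r}(h)(x)\le\alpha^2W_{j,r}$ for all $j,r$, then $\big|\sum_{1\le|S|\le s}c_S(h)J_Sv\big|\le\alpha\,\Gamma v$ at $x$.

(b) If $\mu$ is $(2K,\delta)$-biased and $\deg v\le K$, then $\|\Gamma v\|_\mu$ and $\|v-Jv\|_\mu$ are both at most $\|v^{\rm hi}\|+\sqrt\delta\|v\|_{\rm sp}$. In particular, $\|\Gamma v\|\le\|v\|$ for every $v$.

*Proof.* (a) By (4), the sum equals $\sum_{j,r}\sum_{|U|=r}c_{j,U}(h)\,\phi_{j,r}(L)D_Uv$. Apply Cauchy–Schwarz over $U$.

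(b) The bound on $v-Jv$ follows from (1). For $\Gamma v$, fix $j,r$ and put $P_U=\phi_{j,r}(L)D_Uv$. A character $\chi_A$ survives $D_U$ for exactly $\binom{|o(A)|}r$ sets $U$ of size $r$. So (2) gives
$$\Big(W_{j,r}\sum_U\|P_U\|^2\Big)^{1/2}\le4^{-j}\|v^{\rm hi}\|,\qquad\Big(W_{j,r}\sum_U\|P_U\|_{\rm sp}^2\Big)^{1/2}\le4^{-j}\|v\|_{\rm sp}.$$
The first inequality uses Parseval's identity, and the second uses the triangle inequality over $A$. Apply (1) to each $P_U$ and sum over $j,r$. $\square$

## 5. DNFs

In this section we work in the standard case. Let $f=\bigvee_iT_i$ have width at most $s$, and let $V_i$ be the set of variables of $T_i$. Let $f_i$ indicate that $T_i$ is the first satisfied term, so that $f=\sum_if_i$. Let $\lambda_0=O(s)$ be the bound in Fact 5(b), and put
$$\zeta=2\cdot2^{-k/(8\lambda_0)}.$$

**Lemma 11.** We have $\|f^{>k}\|\le\zeta$ and $\|f-\sum_iI_{V_i}f_i\|\le2\zeta$.

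*Proof.* The first claim follows from Lemma 6(a). It implies $\|f-Jf\|\le\zeta$.

Since $f_i$ is supported on $T_i$, the definitions give $I_{V_i}f_i=T_i\,Jf_i$. Also $c_S(T_i)=0$ for $|S|>s$. So (4) and the second identity in (5) give
$$\sum_iI_{V_i}f_i-Jf=\sum_{j,r}\sum_{|U|=r}\phi_{j,r}(L)D_U\,a_{j,U},\qquad a_{j,U}=\sum_if_i\,c_{j,U}(T_i).$$

If $T_i(x)=1$, then $(T_i)_x=\prod_{b\in V_i}(1-Y_b)$, whatever $x$ is. Thus the vector $(a_{j,U}(x))_{|U|=r}$ is a function of the first satisfied term, and is $\lambda_0$-critical. By Lemma 9, its squared length is at most $W_{j,r}$. Lemma 6(a) gives $\sum_U\|a_{j,U}^{>k}\|^2\le W_{j,r}\zeta^2$.

The coefficient of $\chi_A$ in the $(j,r)$ summand is $\phi_{j,r}(|A|)\sum_{U\subseteq A,\,|U|=r}\hat a_{j,U}(A)$. By Cauchy–Schwarz and (2), its square is at most
$$16^{-j}\,W_{j,r}^{-1}\,\mathbf 1[|A|>k]\sum_U\hat a_{j,U}(A)^2.$$
So this summand has norm at most $4^{-j}\zeta$. Summing over $j,r$ finishes the proof. $\square$

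**Proof of Theorem 2.** By complementation it suffices to treat DNFs. Take $s=w$ and $K=4k$, and let $\mu$ be $(2K,\delta)$-biased. Put $\bar f=1-f$, $Q=\Pi f$ and $v=\Pi\bar f=1-Q$.

Where $f=0$, every $I_{V_i}f_i=T_i\,Jf_i$ vanishes. There, $Q$ equals the polynomial
$$Z=Q-\sum_iI_{V_i}f_i=\Pi\Big(f-\sum_iI_{V_i}f_i\Big).$$
By Lemma 11, $\|Z\|\le2\zeta$.

Where $f(x)=1$, choose a satisfied term $T$. We have $T\bar f=0$ identically, and $J_S\bar f=J_Sv$ for $|S|\le s$. So (5) gives
$$0=J(T\bar f)(x)=Jv(x)+\sum_{1\le|S|\le s}c_S(T)(x)\,J_Sv(x).$$
By Lemmas 9 and 10(a), $|Jv(x)|\le\Gamma v(x)$.

Together, the two cases give the pointwise inequality
$$|f-Q|\le|Z|+|v-Jv|+\Gamma v.$$
By (3) and Lemma 6(b), the spectral norms of $Z$, $v$ and $Q$ are at most $\Lambda=4(4\lambda_0)^K$. Now (1) and Lemma 10(b) give
$$|\mathbb E_\mu f-\mathbb Ef|\le\|f-Q\|_\mu+\delta\Lambda\le4\zeta+4\sqrt\delta\,\Lambda.$$
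This is at most $\varepsilon$ for suitable $k=O(w(\log(1/\varepsilon)+\log^2w))$ and $\delta=w^{-O(k)}$. $\square$

## 6. Proof of Theorem 1

Unfold the circuit into a formula with at most $M=m^{O(1)}$ leaves. We may take $M$ larger than any given constant. After merging adjacent gates of the same type, and complementing if necessary,
$$f=\bigvee_ig_i,\qquad g_i\in\mathcal C:=\mathcal C_{d-1}(M),$$
with at most $M$ indices $i$. If $\varepsilon<1/M$, Corollary 8 proves the theorem. So assume $\varepsilon\ge1/M$. It suffices to obtain error $O(\varepsilon)$.

Set $s=\lceil\log M\rceil$. Choose $k=\Theta(s(\log(1/\varepsilon)+\log^2s))$ so that Section 4 applies and $\zeta\le\varepsilon$. Choose an integer $\lambda=\Theta(\log^{d-2}M)$ such that every member of $\mathcal C$ is $\lambda$-critical. Put
$$B=100k,\qquad p=2^{-13}/\lambda,\qquad K_0=B/p,\qquad K=2^{220}K_0.$$
Then $K$ has the claimed order. Let $\mu$ be $(2K+2,\delta)$-biased, where $\delta=2^{-CK\log\log M}$ for a large constant $C$.

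Since $B=O(s^2)$, both $M$ and $(4B)^{4s}$ are $2^{O(s\log s)}=2^{o(k)}$. So is the number of subsets of $[B]$ of size at most $s$.

### Step 1. Random blocks

Independently assign each variable to at most one block, choosing each block with probability $p/B$. Call this random assignment $\pi$.

Let $\Delta_i(x)=\mathrm{DT}((g_i)_x)$. For uniform $x$, fixing the variables outside the blocks is a $p$-random restriction. A query to a free variable can be answered by querying its block. Hence
$$\Pr_{\pi,x}[\Delta_i(x)\ge t]\le2^{-13t}.\tag{6}$$

Suppose $|A|>K_0$ and $Y\subseteq[B]$. Then $\mathbb E_\pi(-1)^{|Y\cap o(A)|}=(1-2p|Y|/B)^{|A|}\le e^{-2|Y|}$. Therefore
$$\mathbb E_\pi2^{-|o(A)|}=\mathbb E_\pi\prod_b\Big(\tfrac34+\tfrac14(-1)^{|A\cap R_b|}\Big)\le\Big(\tfrac34+\tfrac14e^{-2}\Big)^B\le2^{-33k}.$$
By Markov's inequality,
$$\Pr_\pi[\,|o(A)|<4k\,]\le2^{-29k}\qquad(|A|>K_0).\tag{7}$$

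Call a function $P$ *smooth* if $\|P\|_\infty\le2^B$ and $\|P^{>K_0}\|\le2^{-10k}$.

### Step 2. A smooth decomposition of $f$

For $V\subseteq[B]$ with $|V|\le s$, put $g_{i,V}(x)=\prod_{Y\cap V=\emptyset}g_i(x^Y)$. Order the pairs $(i,V)$. Let $f_{i,V}$ indicate that $(i,V)$ is the first pair with $g_{i,V}=1$, and put $f'=\sum_{i,V}f_{i,V}$. Then $f'\le f$.

If $g_i(x)=1$ and $\Delta_i(x)\le s$, the blocks queried on input $Y=\emptyset$ form a set $V$ with $g_{i,V}(x)=1$. So (6) gives
$$\mathbb E_\pi\|f-f'\|^2\le M^{-12}.\tag{8}$$

Each $(g_{i,V})_x$ depends only on the coordinates in $V$. It is therefore a disjoint union of terms with variable set $V$. Listing these terms in the order of the pairs expresses $f'_x$ as a DNF of width at most $s$. Apply Lemma 11 to every $f'_x$ and average over $x$. For every $\pi$, we obtain
$$\|(f')^{\rm hi}\|\le\varepsilon,\qquad\Big\|f'-\sum_{i,V}I_Vf_{i,V}\Big\|\le2\varepsilon.\tag{9}$$

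Define $a_i=\mathbb E_\pi\sum_VI_Vf_{i,V}$. We claim that
$$\Big\|f-\sum_ia_i\Big\|\le3\varepsilon,\qquad g_ia_i=a_i,\qquad a_i\text{ is smooth}.\tag{10}$$

The first statement follows from (8) and (9). The second holds because $f_{i,V}(x^Y)=1$ with $Y\cap V=\emptyset$ forces $g_i(x)=1$.

For the third, $|\kappa|\le1$ and $\sum_Vf_{i,V}\le1$ give $\|a_i\|_\infty\le2^B$. Let $|A|>K_0$. By (3), (7) and Cauchy–Schwarz over $\pi$, the squared coefficient of $\chi_A$ in $\mathbb E_\pi I_Vf_{i,V}$ is at most $2^{-29k}\,\mathbb E_\pi\hat f_{i,V}(A)^2$. Sum over $A$, take square roots, and sum over $V$. This gives $\|a_i^{>K_0}\|\le2^{o(k)-14k}\le2^{-10k}$.

### Step 3. Fixing good blocks

Put $\bar f=1-f$ and
$$Z_i=\sum_{|S|\le s}c_S(g_i)\,J_S\bar f.$$
Let $\mathcal B$ be the set of points at which some $g_i$ is not tame. We show that some $\pi$ satisfies all of the following.

1. $J_S\bar f$ is smooth for every $|S|\le s$.
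2. $\|f^{\rm hi}\|\le2\varepsilon$.
3. $\sum_i\|Z_i\|\le1/M$.
4. $\mu(\mathcal B)\le M^{-2}$.

By Markov's inequality and the estimates below, each condition fails with probability $o(1)$.

*Condition 1.* The bound $\|J_S\bar f\|_\infty\le2^B$ always holds. By (3), every $\|(J_S\bar f)^{>K_0}\|^2$ is at most the Fourier weight of $\bar f$ on sets with $|A|>K_0$ and $|o(A)|<4k$. By (7), this weight has mean at most $2^{-29k}$.

*Condition 2.* This follows from (8) and (9).

*Condition 3.* The value $\Delta=\Delta_i(x)$ is the same at all points $x^Y$. If $\Delta\le s$, then (5) shows that $Z_i=J(g_i\bar f)=0$ at all these points. In general, Lemmas 9 and 10(a) give $|Z_i|\le|J\bar f|+e^{2\Delta}\,\Gamma\bar f$ there. Lemma 10(b), applied to $\bar f_x$ on $\{0,1\}^B$, then gives $\|(Z_i)_x\|\le2e^{2\Delta}$. By (6),
$$\mathbb E_\pi\|Z_i\|^2\le4\sum_{t>s}e^{4t}2^{-13t}\le M^{-7}.$$

*Condition 4.* Fix $i,j,r$, and put
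$$X=4^{-j}(j/s)^{2j-r}N_{j,r}(g_i),\qquad q=\lceil s/j\rceil.$$
Then $s\le jq\le2s$, so Lemma 9 gives $X^q\le e^{8\Delta_i}$. By (6), $\mathbb E_\pi\mathbb E\,X^q\le2$.

For fixed $\pi$, the function $N_{j,r}(g_i)$ is a linear combination of products of two shifts of $g_i$. The absolute values of its coefficients sum to at most $(4B)^{2j}$. Hence $X^q$ is a linear combination of members of $\mathcal C_{d-1}(2sM)$, with absolute coefficient sum at most $(4B)^{4s}$.

By Corollary 8, $\mu$ fools each of these members with error $(4B)^{-4s}$. Indeed, that corollary requires only $O(\lambda s\log B)=o(K)$ in place of $K$. Therefore $\mathbb E_\pi\mathbb E_\mu X^q\le3$.

A violation of tameness at $(j,r)$ means $X>64^j$, and so $X^q>64^s$. Consequently
$$\mathbb E_\pi\,\mu(\mathcal B)\le3Ms(s+1)\,64^{-s}\le M^{-4}.$$

Fix a $\pi$ satisfying conditions 1–4.

### Step 4. Transfer to $\mu$

Let $P$ be one of the functions $a_i$, or one of the functions $J_S\bar f$ with $|S|\le s$. In either case $P$ is smooth. Let $h\in\mathcal C$. We check the hypotheses of Lemma 7 at depth $d-1$.

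*The tail of $hP$.* Let $z_1,z_2,\dots$ be independent strings whose bits are independently $1$ with probability $1/K$. Put $\nabla_zu(x)=(u(x)-u(x\oplus z))/2$, and define
$$\omega_l(u)^2=\mathbb E\|\nabla_{z_1}\cdots\nabla_{z_l}u\|^2=\sum_A\theta_A^l\,\hat u(A)^2,\qquad\theta_A=\frac{1-(1-2/K)^{|A|}}2.$$
We have $\theta_A\le|A|/K$ always, and $\theta_A\ge1/4$ when $|A|>K$. Thus
$$\omega_k(u)\le2^{-110k}\|u\|+\|u^{>K_0}\|,\qquad\|u^{>K}\|\le4^k\omega_{2k}(u).$$
Lemma 6(a) gives $\|h^{>K_0}\|\le2\cdot2^{-1024B}$. So both $\omega_k(P)$ and $2^B\omega_k(h)$ are at most $2\cdot2^{-10k}$.

The rule $\nabla_z(uu')=(\nabla_zu)u'+u(\cdot\oplus z)\nabla_zu'$ writes a $2k$-fold difference of $hP$ as a sum of $4^k$ products. In each product, one factor carries at least $k$ differences. Bound that factor in $L_2$ and the other in $L_\infty$. This gives $\omega_{2k}(hP)\le4^k\cdot2\cdot2^{-10k}$, and therefore
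$$\|(hP)^{>K}\|\le2\cdot2^{-6k}.$$

*The spectral norm.* The functions $\bar f$ and $f_{i,V}$ lie in $\mathcal C_d(2^{O(k)})$. So $hP$ is a linear combination of members of $\mathcal C_d(2^{O(k)})$, with absolute coefficient sum $2^{O(k)}$. These members are $O(k^{d-1})$-critical, and $k=O(\log^2M)$. Lemma 6(b) gives $\|\Pi(hP)\|_{\rm sp}\le2^{O(K\log\log M)}$. The same bound holds for $\Pi f$ and $\Pi\bar f$. For large $C$, we get
$$\sqrt\delta\,\|\Pi u\|_{\rm sp}\le2^{-6k}\qquad\text{for }u\in\{hP,\ f,\ \bar f\}.\tag{11}$$

Lemma 7 now yields, for all such $h$ and $P$,
$$\|h\,\Pi P-\Pi(hP)\|_\mu\le8M\,2^{-6k}\le2^{-5k}.\tag{12}$$

### Step 5. Conclusion

Put $Q=\Pi f$ and $v=\Pi\bar f=1-Q$. Note that $2^{-k}\le1/M\le\varepsilon$.

*Points where $f=0$.* Since $g_ia_i=a_i$ and $\bar f\le1-g_i$, inequality (12) gives $\|\bar f\,\Pi a_i\|_\mu\le2^{-5k}$. By (1), (10) and (11),
$$\|\bar fQ\|_\mu\le\Big\|\Pi\Big(f-\sum_ia_i\Big)\Big\|_\mu+M2^{-5k}=O(\varepsilon).$$

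*Points where $f=1$.* Put $\widetilde Z_i=\sum_{|S|\le s}c_S(g_i)\,J_Sv$. We have $J_Sv=\Pi J_S\bar f$, and $c_S(g_i)$ is a signed sum of $2^{|S|}$ members of $\mathcal C$. Hence (12) gives $\|\widetilde Z_i-\Pi Z_i\|_\mu\le2^{o(k)-5k}$. By (1) and (11), $\|\Pi Z_i\|_\mu\le\|Z_i\|+2^{o(k)-6k}$. Condition 3 therefore implies
$$\sum_i\|\widetilde Z_i\|_\mu=O(\varepsilon).$$
If $g_i(x)=1$ and $x\notin\mathcal B$, Lemma 10(a) gives $|Jv(x)|\le|\widetilde Z_i(x)|+\Gamma v(x)$.

Thus, outside $\mathcal B$,
$$|f-Q|\le|\bar fQ|+|v-Jv|+\Gamma v+\sum_i|\widetilde Z_i|.$$
The two middle terms have $\mu$-norm $O(\varepsilon)$, by Lemma 10(b), condition 2 and (11). On $\mathcal B$, Cauchy–Schwarz gives
$$\mathbb E_\mu[\mathbf 1_{\mathcal B}|f-Q|]\le\mu(\mathcal B)^{1/2}(1+\|Q\|_\mu)\le3/M.$$
Hence $\mathbb E_\mu|f-Q|=O(\varepsilon)$. Finally, $|\mathbb E_\mu Q-\mathbb Ef|\le2^{-6k}$ by (1) and (11). This proves Theorem 1. $\square$

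## 7. Counting in polynomial time

We follow the bucketing algorithm of [LV96, GMR13]. The new ingredient is a sample space of size $\mathrm{poly}(w)$ for DNFs of width $\Theta(\log w)$. It comes from sandwiching such DNFs between functions with short descriptions. Short descriptions play a similar role in the lower bounds of [LZ26]. We use the following theorem of Lovett, Wu and Zhang.

**Fact 12** ([LWZ20, Theorem 1.1]). Every width-$b$ DNF has a sub-DNF with at most $(2+\frac1b\log\frac1\gamma)^{O(b)}$ terms that differs from it on at most a $\gamma$ fraction of inputs.

Assume that $N$ is large and $n\le N$. Set
$$w=\lceil2\log N\rceil,\qquad\eta=w^{-a-2},\qquad b=\lfloor c\log w\rfloor.$$
For $\gamma\ge w^{-a-4}$, Fact 12 gives $w^{O(c\log(1/c))}$ terms. Choose the constant $c\in(0,1/2)$ so that this is at most $w^{0.1}$. Call a width-$b$ DNF *short* if it has at most $w^{0.1}$ terms.

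**Sandwiching.** For a short DNF $F$, let $F^+$ be the OR of all terms $T$ that have width at most $b$, use only variables of $F$, and satisfy $\Pr[F=0\mid T=1]\le\eta/w$.

**Lemma 13.** For every width-$b$ DNF $g$, there is a short $F$ with $F\le g\le F^+$ and $\mathbb E[F^+-F]\le2\eta$.

*Proof.* Take $F$ from Fact 12 with $\gamma=2^{-b}\eta/w$. Every term $T$ of $g$ then satisfies $\Pr[F=0\mid T=1]\le\eta/w$. Deleting the literals of $T$ on variables outside $F$ does not change this probability. Hence $g\le F^+$.

Now apply Fact 12 to $F^+$ with $\gamma=\eta$. Except for a set of measure $\eta$, the function $F^+$ is covered by at most $w$ of its terms. Each of these meets $\{F=0\}$ in measure at most $\eta/w$. $\square$

**A small sample space.** Let $q$ be uniform among the first $\lceil w^3/\eta\rceil$ primes. All these primes are at most some $n'=\mathrm{poly}(w)$. A positive integer below $n$ has at most $w$ prime factors. So the map $u\mapsto u\bmod q$ is injective on any fixed set of at most $w$ indices, with probability at least $1-\eta$.

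There are $2^{o(w)}$ short DNFs $F$ on $n'$ variables. Each $F$ and each $F^+$ depends on at most $w^{0.2}$ variables. All their truth tables can therefore be computed in time $2^{o(w)}$. A standard $\lceil w^{0.2}\rceil$-wise independent space, of size $2^{o(w)}$, gives all of them their exact means.

By Hoeffding's inequality, some multiset $\Omega_0$ of $O(w/\eta^2)$ points from this space preserves all these means to within $\eta$. The method of conditional probabilities [Rag88] finds one in time $2^{o(w)}$.

Let $\Omega$ be the multiset of strings $(z_{u\bmod q})_{u\in[n]}$, over all $z\in\Omega_0$ and all choices of $q$. Then $|\Omega|=\mathrm{poly}(w)$. The operation $F\mapsto F^+$ commutes with injective renaming of variables. So $\Omega$ fools every short $F$ on $n$ variables, and its $F^+$, with error $2\eta$. By Lemma 13, $\Omega$ fools every width-$b$ DNF with error $4\eta$.

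**Proof of Theorem 4.** Delete the terms of $f$ of width greater than $w$. This changes $\mathbb Ef$ by at most $1/N$.

Choose a constant $C$ with $(e/C)^b\le\eta$. Let $B$ be a power of two in $[Cw/b,\,2Cw/b]$. For large $N$ we have $B\le w$. Assign variable $u$ to bucket $h(u)=h'(u\bmod q)$, where $h'$ comes from a $b$-wise independent family of maps into $[B]$. There are $2^{O(\log^2w)}$ choices of $h$.

A fixed term has more than $b$ variables in some bucket with probability at most
$$\eta+B\binom wbB^{-b}\le\eta+B(e/C)^b\le2w\eta.$$
Let $f_h$ consist of the terms with at most $b$ variables in every bucket. Then $f_h\le f$. Each input accepted by $f$ is accepted by $f_h$ with probability at least $1-2w\eta$ over $h$. Hence $\max_h\mathbb Ef_h$ is within $2w\eta$ of $\mathbb Ef$.

For each $h$, compute the mean of $f_h$ when every bucket takes its bits from an independent element of $\Omega$. Fixing all buckets but one leaves a width-$b$ DNF. By a hybrid argument over the buckets, the computed mean is within $4B\eta\le4w\eta$ of $\mathbb Ef_h$.

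Output the largest computed mean. The total error is at most $6w\eta+1/N\le(\log N)^{-a}$. The number of evaluations is
$$2^{O(\log^2w)}\,|\Omega|^B=2^{O(\log^2w)}\,w^{O(w/\log w)}=2^{O(w)}=\mathrm{poly}(N).\qquad\square$$
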